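\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Net}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[The cusp problem]{Undecidability of the cusp problem for Fuchsian lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be any real quadratic field. We show that no algorithm decides whether a given point of $K\cup\{\infty\}$ is a cusp of a given lattice of $\PSL(2,\RR)$ with entries in $K$, even if the topological type of the quotient surface is fixed. The same holds for hyperbolic fixed points and for the orbit problem. Membership in the limit set of a finitely generated Fuchsian group over $K$ is undecidable as well. We also give an explicit non-uniform lattice for which a point of the trace field has trivial stabilizer. The surfaces are glued from punctured ideal polygons so that the continued fraction of one quadratic irrational simulates a counter machine with unbounded memory.
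\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
In \cite{Ros}, Rosen attached a continued fraction to each Hecke group and proved that the cusps of the group are the numbers whose expansion terminates. How to recognize these numbers is an old problem, and it arises for every non-uniform lattice $\Gamma<\PSL(2,\RR)$ with entries in a real number field $K$. We call it the {\em cusp problem}: given generators of $\Gamma$ and a point $x\in K\cup\{\infty\}$, decide whether a parabolic element of $\Gamma$ fixes $x$. A search through $\Gamma$ eventually confirms any cusp, so the difficulty lies in certifying that a point is not one.

Over fields of degree one and two there are many lattices for which every point of $K$ is a cusp. They include the pseudomodular groups of Long and Reid \cite{LR} and of Lou, Tan and Vo \cite{LTV1}. After normalization, they also include the Hecke groups and lattice Veech groups with quadratic invariant trace field, by work of Leutbecher \cite{Leu} and McMullen \cite{Mc1,Mc2}; see also Panti \cite{Pan}. For other lattices, individual points have been excluded by congruences, or by finding a hyperbolic element which fixes them \cite{LR,AS,Win}. If every point of $K$ were fixed by a nontrivial element, a search would solve the cusp problem. For Hecke groups whose invariant trace field has degree at least three, Winsor \cite[Section 1]{Win} lists the following questions as open. Is there a point with trivial stabilizer? Is there an algorithm which recognizes cusps, or hyperbolic fixed points? As far as we know, these questions were also open for the class of all non-uniform lattices over number fields. We settle them for that class, and quadratic fields suffice.

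The first question is answered by a small example.

\begin{thm}{\rm (Theorem \ref{thm:example})}
There is a lattice with matrix entries in $\QQ(\sqrt2)$ and invariant trace field $\QQ(\sqrt2)$ which uniformizes a sphere with six punctures, and in which no nontrivial element fixes $\sqrt2$.
\end{thm}

Our main result is that the second question has a negative answer.

\begin{thm}{\rm (Theorem \ref{thm:main} and Corollary \ref{cor:main})}\label{thm:intro}
Let $K$ be a real quadratic field. There is a surface $S$ such that none of the following can be decided by an algorithm, given generators in $\PSL(2,K)$ of a lattice $\Gamma$ with $\HH/\Gamma$ homeomorphic to $S$:
\begin{itemize}
\item[(i)] whether $\infty$ is a cusp of $\Gamma$;
\item[(ii)] whether $\infty$ is fixed by a hyperbolic element of $\Gamma$;
\item[(iii)] whether two given points of $K\cup\{\infty\}$ lie in the same $\Gamma$-orbit.
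\end{itemize}
It is also undecidable whether $\infty$ lies in the limit set of a given finitely generated Fuchsian subgroup of $\PSL(2,K)$.
\end{thm}

\noindent{\em Remark:}
\begin{itemize}
\item Discreteness, and membership in discrete groups, are decidable in this setting; see Markowitz \cite{Mar}. So one can decide whether $\Gamma$ contains a given translation, but not whether it contains any nontrivial translation.
\item The lattice is part of the input. We make no claim about a single lattice, in particular about a Hecke group, or about the case $K=\QQ$.
\end{itemize}

\medskip

Moore \cite{Moo} and Koiran, Cosnard and Garzon \cite{KCG} simulated Turing machines by maps of the plane, storing half of the tape in each coordinate. Here we have only one coordinate, and each digit is lost once it is read. We therefore store the data in a periodic continued fraction $x=[u;v,u,v,\ldots]$, which can be read any number of times. If $m$ divides $u$, then
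\[x/m=[u/m;\,mv,\,u/m,\,mv,\ldots],\]
a simple case of the classical rules for multiplying continued fractions (see \cite{Ran}). Thus the exponents of the primes in $v$ can serve as counters, as in the work of Minsky \cite{Min} and Conway \cite{Con}. The product $uv$ is preserved, so this memory is bounded. The main new step is that when $v=1$, the product can be changed by using a unit of $K$, and that both operations can be carried out inside one discrete group. The geometry requires a reversible computation. For this we use the tree traversal of Lange, McKenzie and Tapp \cite{LMT}, and Bennett's idea \cite{Ben} of undoing a computation with a second copy of the machine.

\medskip

Section \ref{s:tiles} constructs lattices from punctured ideal polygons and proves Theorem \ref{thm:example}. Section \ref{s:networks}, which involves no geometry, turns a counter machine into a network of reversible switches. Section \ref{s:realize} builds a surface from this network, and section \ref{s:main} deduces Theorem \ref{thm:intro}.

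\section{Punctured tiles, jigsaws and trajectories}\label{s:tiles}
Throughout, $K\subset\RR$ is a real quadratic field and $\HH$ is the upper half-plane. We regard $\PGL^+(2,K)$, the group of classes of matrices over $K$ with positive determinant, as a subgroup of $\PSL(2,\RR)$. If $\Gamma<\PGL^+(2,K)$, the subgroup $\Gamma^{(2)}$ generated by squares lies in $\PSL(2,K)$. For a lattice $\Gamma$, the trace field of $\Gamma^{(2)}$ is a commensurability invariant, the invariant trace field.

\subsection{Basic definitions}
We use a variant of the jigsaws of \cite{LTV1}, with punctured polygons in place of marked triangles.

\begin{defn}(Tiles, ports, joints and jigsaws)
\begin{enumerate}
\item A {\it tile} is specified by a positive integer $w$, its {\it width}, a non-empty finite set of {\it ports} $p\in K/w\ZZ$, and a positive {\it radius} $\rho(p)\in K$ for each port. We require the intervals $[p-\rho(p),p+\rho(p)]$ to be pairwise disjoint as $p$ runs over all representatives of all ports. The components of their complement in $\RR$ are the {\it gaps}.
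\item Let $\widetilde Q\subset\HH$ be the closed convex region above the geodesics spanning these intervals and gaps. The tile is $Q=\widetilde Q/w\ZZ$, an ideal polygon with one puncture. Its {\it vertices} are the endpoints of the intervals.
\item A {\it jigsaw} $J$ consists of finitely many tiles, a base tile $Q_0$ among them, and a collection of disjoint pairs of ports, called {\it joints}. The {\it weight} of the joint $\{p,p'\}$ is $c=\rho(p)\rho(p')$, and we glue the two corresponding sides by
\begin{equation}\label{eqn:glue}
z\longmapsto p'-\frac{c}{z-p}.
\end{equation}
The remaining sides are {\it free}. Let $X_J$ be the component of the glued surface which contains $Q_0$, and let $D_J$ be its double along the free sides.
\end{enumerate}
\end{defn}

The map (\ref{eqn:glue}) takes $|z-p|>\rho(p)$ to $|z-p'|<\rho(p')$, so the two tiles lie on opposite sides of their common side. Its inverse is obtained by exchanging $p$ and $p'$. The topological type of $D_J$ depends only on the cyclic order of the ports on each tile, on which ports are joined, and on the choice of base tile.

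\begin{defn}(Positions, moves and trajectories)
A {\it position} is a pair $(Q,y)$, where $Q$ is a tile of width $w$ and $y\in\RR/w\ZZ$. Suppose that $0<|y-p|<\rho(p)$, where $p$ is a port of $Q$ joined with weight $c$ to a port $p'$ of $Q'$. Then $(Q,y)$ {\it moves} to
\[\Big(Q',\ p'-\frac{c}{y-p}\Big).\]
The {\it trajectory} of $x\in\RR$ is the sequence of positions obtained from $(Q_0,x)$ by moving for as long as possible.
\end{defn}

\subsection{Basic properties}

\begin{lem}\label{lem:lattice}
The surface $D_J$ is complete and has finite area. Write $D_J=\HH/\Gamma_J$, with $\widetilde Q_0$ covering $Q_0$. Let $H_J<\Gamma_J$ be the stabilizer of the lift $\widetilde X$ of $X_J$ which contains $\widetilde Q_0$. Then:
\begin{enumerate}
\item $\Gamma_J<\PGL^+(2,K)$, and every vertex of a lifted tile is a cusp of $\Gamma_J$.
\item The groups $\Gamma_J^{(2)}$ and $H_J^{(2)}$ have finite index in $\Gamma_J$ and $H_J$. Generators of all four groups can be computed from $J$.
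\item If a joint of $X_J$ has irrational weight, the invariant trace field of $\Gamma_J$ is $K$.
\end{enumerate}
\end{lem}

\begin{proof}
The vertical geodesics above the vertices cut each tile into finitely many ideal triangles. Hence $D_J$ has finite area, and it is complete provided that the holonomy around each end is parabolic \cite[Section 3.4]{Thu}. At the puncture of a tile the holonomy is $z\mapsto z+w$. Each vertex of a tile is an endpoint of a gap, so in $X_J$ at most two corners meet there, and together they are bounded by two free sides. The holonomy at this end of $D_J$ is therefore the product of the reflections in two distinct geodesics with a common endpoint, which is parabolic.

Consider the finite graph with a node for each tile of $D_J$ and an edge for each pair of glued sides. A spanning tree gives free generators of $\Gamma_J$, one for each tile and one for each edge outside the tree. They are explicit products of translations, maps (\ref{eqn:glue}), and reflections in free sides, all of which have matrices over $K$. The same applies to $H_J$. In a finitely generated free group the squares generate the kernel of the map to mod $2$ homology, and the Reidemeister--Schreier process gives generators of this kernel. This proves (1) and (2).

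Finally, suppose that tiles of widths $w,w'$ are joined with weight $c$. The squares of the parabolic generators at their punctures are simultaneously conjugate to $z\mapsto z+2w$ and $z\mapsto z/(1-2w'z/c)$. The product has trace $\pm(2-4ww'/c)$, which gives (3).
\end{proof}

A trajectory records a cutting sequence. The next lemma is the form of the usual criterion for cusps and hyperbolic fixed points that we need; compare \cite{Ros} and \cite[Section 6]{LTV2}.

\begin{lem}\label{lem:trajectory}
Consider the trajectory of $x\in\RR$.
\begin{itemize}
\item[(a)] If it reaches a vertex of a tile, then $x$ is a cusp of $\Gamma_J$.
\item[(b)] If it reaches a point of a gap, then $x$ is not a limit point of $H_J$.
\item[(c)] If a position occurs twice, then $x$ is a hyperbolic fixed point of $\Gamma_J$.
\item[(d)] If it contains infinitely many distinct positions, then $x$ has trivial stabilizer in $\Gamma_J$ and is a limit point of $H_J$.
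\end{itemize}
\end{lem}

\begin{proof}
The lifts of the tiles and of their mirror images form a locally finite tessellation of $\HH$. Every side is a complete geodesic, so the dual graph is a tree. A lift $T$ of a tile $Q$ has a chart $g\colon T\to\widetilde Q$, unique up to translation by $w\ZZ$, and the stabilizer of $T$ is generated by a parabolic element. Let $(Q_j,y_j)$ be the trajectory. By induction there are lifts $T_0=\widetilde Q_0,T_1,\ldots$ in $\widetilde X$, with charts $g_j$, such that $g_j(x)=y_j$ and $T_{j+1}$ lies across the side of $T_j$ which separates $T_j$ from $x$. In particular the $T_j$ are distinct.

Part (a) now follows from Lemma \ref{lem:lattice}. In (b), a free side separates $x$ from the $H_J$-invariant convex set $\widetilde X$, so $x$ is not a limit point.

Suppose that the trajectory is infinite. A ray from $T_0$ to $x$ then crosses infinitely many sides. A small horoball at a cusp meets only the sides ending at that cusp, so a ray to a cusp crosses only finitely many. Thus $x$ is not a cusp. The sides $T_j\cap T_{j+1}$ converge to $x$ by local finiteness, and they lie in finitely many $H_J$-orbits, so $x$ is a limit point of $H_J$.

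If the $i$th and $j$th positions agree, where $i\ne j$, the trajectory is infinite. For a suitable choice of charts, $g_j^{-1}g_i$ is a nontrivial element of $\Gamma_J$ fixing $x$. Since $x$ is not a cusp, this element is hyperbolic, which proves (c).

For (d), orient every edge of the dual tree towards $x$. Since $x$ is not a cusp, each node has exactly one outgoing edge, so any two infinite directed paths merge. If $\gamma\in\Gamma_J\setminus\{1\}$ fixes $x$, it preserves the orientation of the tree, and hence $\gamma T_i=T_j$ for some $i,j$. As $\gamma$ is not parabolic, $i\neq j$. Now $Q_i=Q_j$ and $g_j\gamma$ is a chart of $T_i$, so the $i$th and $j$th positions agree. The trajectory is then eventually periodic, contrary to the hypothesis.
\end{proof}

\subsection{An example}
Let $\eps>1$ be a unit of $K$ of norm $1$ and put $\delta=1/(\eps-\eps^{-1})$. For every integer $k$ the number $\delta(\eps^k-\eps^{-k})$ is a polynomial in $\eps+\eps^{-1}$ with integer coefficients. Hence
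\begin{equation}\label{eqn:lucas}
\delta\eps^{k}\equiv\delta\eps^{-k}\pmod{\ZZ}.
\end{equation}

\begin{thm}\label{thm:example}
Let $J$ consist of two tiles of width $8$, each with the single port $0$ of radius $2+\sqrt2$, joined to each other. Then $D_J$ is a sphere with six punctures, the invariant trace field of $\Gamma_J$ is $\QQ(\sqrt2)$, and $\sqrt2$ has trivial stabilizer in $\Gamma_J$.
\end{thm}

\begin{proof}
The surface $X_J$ is an ideal bigon with two punctures, so its double is a sphere with six punctures. The weight of the joint is the irrational number $2\eps$, where $\eps=3+2\sqrt2$. Here $8\delta=\sqrt2$. For $k\ge0$ the position $\pm\sqrt2\,\eps^{-k}$ moves to $\mp\sqrt2\,\eps^{k+1}$, which is congruent to $\mp\sqrt2\,\eps^{-k-1}$ modulo $8$ by (\ref{eqn:lucas}). So Lemma \ref{lem:trajectory}(d) applies.
\end{proof}

\section{Counter machines and reversible networks}\label{s:networks}

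\subsection{Networks}
Given {\it bounds} $b=(b_1,b_2,b_3)\in\ZZ_{\ge0}^3$, a {\it signal} is a vector $a\in\ZZ^3$ with $0\le a_i\le b_i$ for each $i$.

\begin{defn}(Switches, networks and runs)
\begin{enumerate}
\item A {\it switch} has inputs $0,1$ and outputs $0,1$, and carries one condition, of the form $a_i>0$ or $a_i<b_i$. A signal at input $j$ leaves by output $1-j$ if the condition holds, and by output $j$ otherwise.
\item A {\it network} consists of finitely many switches, an extra output called the {\it source}, an extra input called the {\it sink}, and {\it wires} from outputs to inputs. No two wires share an end. Each wire either leaves the signal unchanged or adds a specified $\pm1$ to a specified coordinate. One wire is {\it marked}.
\item The {\it run} with bounds $b$ is the path followed by the signal $0$ from the source. It is {\it complete} if it stays within the bounds, never meets an output without a wire, and reaches the sink with the signal $0$. We call $b$ {\it accepting} if the run uses the marked wire.
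\end{enumerate}
\end{defn}

The network itself does not depend on $b$. We will use switches in two special ways. In a {\it fork} only input $0$ is used, and the signal leaves by the {\it true} output $1$ or the {\it false} output $0$ according to the condition. In a {\it merge} only output $0$ is used. It collects the signals which satisfy the condition from the {\it true} input $1$, and those which do not from the {\it false} input $0$.

\subsection{Simulation of a counter machine}
A two-counter machine has finitely many states and two non-negative integer counters. Each state other than the halting state carries one instruction. This either increases a counter and passes to a given state, or tests a counter, decreases it if it is positive, and passes to one of two given states according to the result. By Minsky's theorem \cite[Chapter 14]{Min}, there is such a machine for which
\[\E=\{e\ge0 ~|~ \hbox{the machine halts when started with counters }(e,0)\}\]
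is not recursive. We fix this machine.

\begin{prop}\label{prop:network}
There is a network $\Net$ with the following properties.
\begin{itemize}
\item[(a)] For all bounds $b$, the run is complete and uses the marked wire at most once.
\item[(b)] If $b_3\notin\E$, then $b$ is not accepting.
\item[(c)] If $b_3\in\E$, then $b$ is accepting whenever $b_1$ and $b_2$ are large enough in terms of $b_3$.
\end{itemize}
\end{prop}

\begin{proof}
Add a third counter and a new initial state. Starting from $a=0$, the enlarged machine increases $a_3$ and $a_1$ in turn until both equal $b_3$, which it detects by testing $a_3=b_3$, and then starts the given machine. We describe it by transitions between states, of four kinds: increase $a_i$, which applies if $a_i<b_i$; decrease $a_i$, which applies if $a_i>0$; and the tests $a_i=0$ and $a_i=b_i$, which apply if they hold and leave $a$ unchanged. The enlarged machine halts exactly when the given machine halts on $(b_3,0)$ without exceeding $b_1$ or $b_2$. So it suffices to find a network whose run is always complete, and uses the marked wire once if the enlarged machine halts and never otherwise.

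\medskip
\noindent{\it The tour.} We follow \cite{LMT}. A configuration is a pair consisting of a state and a signal. The configurations form a finite directed graph, with an edge for each applicable transition. Each configuration has at most one outgoing edge, and a halting one has none. Let $C$ be the connected component of the initial configuration. If $C$ contains a halting configuration, it has fewer edges than nodes. It is then a tree, every other configuration in $C$ has an outgoing edge, and all directed paths lead to the halting one. Thus either the machine halts and $C$ is a tree with exactly one halting configuration, or the machine does not halt and $C$ has none.

Give each transition two {\it slots}, one at its initial state and one at its final state. Add one more slot $s_0$ at the initial state of the machine, and choose a slot $s_1$ at the halting state. Let $\sigma$ permute the slots at each state in a single cycle. It acts on pairs $(s,a)$, consisting of a slot and a signal, and its cycles there are the configurations. Each edge of the configuration graph has two such pairs as its ends. Let $\iota$ exchange the two ends of every edge and fix all other pairs.

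The permutation $\sigma\iota$ acts on a finite set, so the orbit of $(s_0,0)$ is a cycle, and this cycle stays in $C$. If $C$ is a tree, the cycle contains every pair belonging to $C$. Indeed, multiplying $\sigma$ by the transpositions of the edges of $C$, one at a time, merges two cycles at each step. Consequently the cycle passes through the slot $s_1$ once if the machine halts, and never otherwise.

\medskip
\noindent{\it The network.} We build blocks, with one entrance and one exit for each slot, which carry out $\iota$.
\begin{itemize}
\item A test transition needs one switch, carrying the negation of the test. Its inputs $0,1$ are the entrances of the two slots, and its outputs $1,0$ are the respective exits.
\item Consider a transition which changes $a_i$. Let $s$ be the slot at which $a_i$ is smaller and $s'$ the other slot. The entrance and exit of $s$ are a fork and a merge with condition $a_i<b_i$. Those of $s'$ are a fork and a merge with condition $a_i>0$. Wire the false output of each fork to the false input of the merge of the same slot. Wire its true output to the true input of the other merge, adding $1$ to $a_i$ from $s$ to $s'$ and $-1$ from $s'$ to $s$.
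\item For $s_0$, take forks $F_i$ and merges $M_i$ with condition $a_i>0$, for $i=1,2,3$. The entrance is $F_1$ and the exit is $M_1$. Wire the true output of $F_i$ to the true input of $M_i$. Wire the false outputs of $F_1,F_2,F_3$ to $F_2$, $F_3$ and the sink, respectively. Feed the false inputs of $M_1,M_2,M_3$ from $M_2$, $M_3$ and the source, respectively. A non-zero signal passes from the entrance to the exit. The zero signal passes from the entrance to the sink, and from the source to the exit.
\end{itemize}
Finally, wire the exit of each slot $s$ to the entrance of $\sigma(s)$, and mark the wire which ends at the entrance of $s_1$. The run goes once round the cycle of $(s_0,0)$ and then reaches the sink with the signal $0$, as required.
\end{proof}

\section{Jigsaws from networks}\label{s:realize}
For each $e\ge0$ we construct a jigsaw in which one trajectory performs runs of $\Net$ with $b_3=e$ and varying $b_1,b_2$. The runs are indexed by odd positive integers $n$, called {\it stages}.

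\subsection{Choice of the unit}

\begin{lem}\label{lem:unit}
There is a prime $\ell\ge7$, depending only on $K$, with the following property. Given $e\ge0$, one can compute a unit $\eps>100$ of norm $1$ and a rational number $0<\theta\le 1/(100\ell^2)$ such that, for odd $n\ge1$, the number
\begin{equation}\label{eqn:N}
N_n=\theta(\eps^n+\eps^{-n}-2)
\end{equation}
is an integer satisfying
\[N_n\equiv\ell^e \pmod{4\ell^e},\qquad \ord_\ell N_n=e,\qquad 15^j\mid N_n\ \hbox{ if }n=15^j.\]
\end{lem}

\begin{proof}
For a unit $\eps>1$ of norm $1$ and odd $n$, put
\[M(\eps)=\eps+\eps^{-1}-2,\qquad W_n(\eps)=\sum_{|j|<n/2}\eps^j.\]
Then $M(\eps^n)=M(\eps)W_n(\eps)^2$. Moreover $W_n$ is a polynomial in $\eps+\eps^{-1}$ with integer coefficients. Its values at $\eps=\pm1$ show that
\begin{equation}\label{eqn:W}
W_n(\eps)\equiv n\pmod{M(\eps)},\qquad W_n(\eps)\equiv\pm1\pmod{M(\eps)+4}.
\end{equation}
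Choose such a unit $\eps_0$ congruent to $1$ modulo $120$. Then $120$ divides $M(\eps_0)$, so $M(\eps_0)/4+1$ is prime to $30$. Let $\ell$ be one of its prime factors. By (\ref{eqn:W}), every odd power $\eps$ of $\eps_0$ satisfies $120\mid M(\eps)$ and $\ell\mid M(\eps)+4$.

Take the least positive odd power with $M(\eps)\ge100\ell^{e+2}$, and put $\theta=\ell^e/M(\eps)$. Then $N_n=\ell^eW_n(\eps)^2$. By (\ref{eqn:W}), $W_n(\eps)$ is odd and prime to $\ell$, which gives the first two assertions. The third follows by induction from $W_{15n}(\eps)=W_n(\eps)W_{15}(\eps^n)$, whose last factor is divisible by $15$ by (\ref{eqn:W}).
\end{proof}

Put $(\ell_1,\ell_2,\ell_3)=(3,5,\ell)$. At stage $n$ we use the bounds
\[b(n)=(\ord_3N_n,\ \ord_5N_n,\ e),\]
and we represent a signal $a$ by the odd integers
\[v=\ell_1^{a_1}\ell_2^{a_2}\ell_3^{a_3},\qquad u=N_n/v.\]
The conditions $a_i>0$ and $a_i<b_i$ become $\ell_i\mid v$ and $\ell_i\mid u$.

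\subsection{Standard joints}
Most of our tiles will be assigned a type, $A$ or $B$. At stage $n$, write $t=\eps^n$. A signal determines a {\it quotient} $d$ and a {\it remainder} $r$ on each such tile, as follows.
\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{c|c|c|c}
\hbox{type} & d & r & d+r\\ \hline
A & u & \theta(1-t^{-1})/v & \theta(t-1)/v\\
B & -v & -v/(t-1) & -vt/(t-1)
\end{array}
\]
The last entry of the first row follows from (\ref{eqn:N}). In both rows $d$ is an odd integer. Also $0<|r|<\theta$, because $1\le v\le N_n<\theta(t-1)$.

\begin{defn}(Standard joints)
A {\it standard joint} is directed, and has a {\it multiplier} $m$. Either it goes from an $A$-tile to a $B$-tile and $m=1$, or it goes from a $B$-tile to an $A$-tile and $m$ is $1$ or one of the $\ell_i^{\pm1}$. Its weight is $c=\theta/m$. Its first port has radius $1/(10\ell)$ and its second has radius $10\ell c$.
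\end{defn}

Both radii lie in $(\theta,1/10]$. The next lemma shows that a standard joint transmits a signal in either direction.

\begin{lem}\label{lem:joint}
Let a standard joint with multiplier $m$ go from the port $p$ of $Q$ to the port $p'$ of $Q'$. Suppose that $v$ and $mv$ both represent signals. Let $d,r$ belong to $v$ on $Q$, and let $d',r'$ belong to $mv$ on $Q'$. Then there are moves
\[(Q,\ p+r)\longrightarrow(Q',\ p'+d'+r'),\qquad (Q',\ p'-r')\longrightarrow(Q,\ p-d-r).\]
\end{lem}

\begin{proof}
Both moves are defined, since $r$ and $r'$ are non-zero and smaller in absolute value than the radii. For both kinds of standard joint the table gives
\[r(d'+r')=r'(d+r)=-\theta/m=-c.\]
Now apply (\ref{eqn:glue}) and its inverse.
\end{proof}

Thus a signal which enters a tile by the port $p$ leaves it by the port $p+d$, if that port belongs to an outgoing standard joint. We call the resulting sequence of tiles and joints the {\it route} of the signal. By the second move in Lemma \ref{lem:joint}, the same route can be travelled backwards, with all remainders negated.

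\subsection{Switches}
For an odd positive integer $q$, the {\it adder} modulo $q$ is a tile of width $2q$ with a port at each integer class. The even classes are its entries and the odd classes its exits. We label the entries, and likewise the exits, by their residues modulo $q$. Ports belonging to no joint are given radius $1/10$. Since $d$ is odd, a route which enters at label $k$ leaves at label $k+d$. The adder modulo $1$ is called a {\it plain tile}.

Consider a switch with condition $\ell_i\mid u$ or $\ell_i\mid v$. We build it from four layers of tiles, of types $A,B,A,B$ in this order. The entries and the exits of each layer are indexed by pairs $(j,k)\in\{0,1\}\times\ZZ/\ell_i\ZZ$. An {\it active} layer consists of two adders modulo $\ell_i$, one for each $j$, and takes $(j,k)$ to $(j,k+d)$. A {\it passive} layer consists of one plain tile for each pair, and takes $(j,k)$ to itself. For the condition $\ell_i\mid u$, the $A$-layers are active and the $B$-layers passive. For $\ell_i\mid v$ the roles are exchanged.

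Connect the exits of each layer to the entries of the next by standard joints with multiplier $1$. From the first layer to the second, and from the third to the fourth, join equal indices. From the second layer to the third, use the bijection
\[(j,0)\mapsto(1-j,0),\qquad (j,k)\mapsto(j,-k)\quad\hbox{for }k\ne0.\]
Input $j$ of the switch is the entry $(j,0)$ of the first layer, and output $j$ is the exit $(j,0)$ of the last.

The two active layers have the same quotient $d$, and $\ell_i\mid d$ exactly when the condition holds. The route from input $j$ is therefore
\[(j,0)\longrightarrow(j,d)\longrightarrow(j',-d)\longrightarrow(j',0),\]
where $j'=1-j$ if the condition holds and $j'=j$ otherwise. So these tiles act as the required switch.

\subsection{Assembling the jigsaw}
Put $h=\ell^e+\theta$ and $\delta=1/(\eps-\eps^{-1})$. Below, $\eta\in\{+1,-1\}$, and in superscripts we abbreviate it to its sign.

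\begin{defn}\label{def:J}(The jigsaws $J_e^1$, $J_e^2$ and $J_e^3$)
\begin{enumerate}
\item Take two copies $\Net^+$ and $\Net^-$ of $\Net$, and exchange the final ends of their marked wires. Replace each switch by its four layers, and each source by the exit of a plain $B$-tile.
\item For each $\eta$, add a {\it hub} $Z^\eta$. This is an $A$-tile of width $4\ell^e$ with ports $0,h,-h$. A standard joint goes from its port $h$ to the entry of the source tile of $\Net^\eta$. Its port $-h$ serves as the sink of $\Net^\eta$.
\item Replace each wire by a standard joint. The multiplier is $\ell_i^{\pm1}$ if the wire adds $\pm1$ to $a_i$, and is $1$ otherwise.
\item For each $\eta$, add a tile $R^\eta$ of width $1$ with a port at $0$. Join this port to the port $0$ of $Z^\eta$ with weight $\theta\delta\eps^\eta$. For $\eta=+1$ the radii are $1/10$ on $R^+$ and $10\theta\delta\eps$ on $Z^+$. For $\eta=-1$ they are $\delta/4$ on $R^-$ and $4\theta/\eps$ on $Z^-$.
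\item Give $R^-$ two more ports $\pm p$, both of radius $\rho$, and join them to each other. The three choices
\[(p,\rho)=(2\delta,\delta),\qquad (5\delta/4,\,3\delta/4),\qquad (3\delta,\delta)\]
define $J_e^1$, $J_e^2$ and $J_e^3$, respectively. The base tile is $Z^+$.
\end{enumerate}
\end{defn}

We check that the intervals on each tile are disjoint. Note that $\delta<1/99$ and $1<\delta\eps<2$. On every tile other than $R^-$, the radii are at most $1/10$ and the ports are at least $1$ apart. On $R^-$, the intervals about $\pm p$ lie in $\pm[\delta/2,4\delta]$, so they miss $[-\delta/4,\delta/4]$ and lie in $(-1/2,1/2)$.

The network $\Net$ and the prime $\ell$ do not depend on $e$. Hence all these jigsaws have the same pattern of tiles, cyclically ordered ports and joints, and their doubles are homeomorphic.

\begin{prop}\label{prop:stage}
Let $n\ge1$ be odd. The following hold in each of the three jigsaws, for each $\eta$ and either choice of sign.
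\begin{itemize}
\item[(a)] Finitely many moves take $(Z^\eta,\pm\theta\eps^n)$ to $(Z^{\eta'},\mp\theta\eps^{-n})$. Here $\eta'=-\eta$ if $b(n)$ is accepting, and $\eta'=\eta$ otherwise.
\item[(b)] If $(\eta,n)\ne(-1,1)$, two moves take $(Z^\eta,\mp\theta\eps^{-n})$ to $(Z^\eta,\mp\theta\eps^{n+2\eta})$.
\item[(c)] The position $(Z^-,\mp\theta\eps^{-1})$ moves to $(R^-,\pm\delta)$.
\end{itemize}
\end{prop}

\begin{proof}
Consider the route at stage $n$ which leaves $Z^\eta$ by the port $h$ with $v=1$. After the source tile it follows the run of $\Net$ with bounds $b(n)$, changing copies whenever the run uses the marked wire. By Proposition \ref{prop:network}(a), every value of $v$ along it represents a signal, and it enters $Z^{\eta'}$ by the port $-h$ with $v=1$. In the same way, the route from $Z^{\eta'}$ ends at $Z^\eta$.

On a hub with $v=1$ we have $d=N_n$ and $r=\theta(1-\eps^{-n})$. Apply Lemma \ref{lem:joint} forwards along the first route and backwards along the second. This takes
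\[(Z^\eta,\ h+r)\ \hbox{ to }\ (Z^{\eta'},\ -h+d+r),\qquad (Z^\eta,\ -h-r)\ \hbox{ to }\ (Z^{\eta'},\ h-d-r).\]
By Lemma \ref{lem:unit}, $h\equiv N_n+\theta$ modulo the width $4\ell^e$. Hence, using (\ref{eqn:N}),
\[h+r\equiv N_n+2\theta-\theta\eps^{-n}=\theta\eps^n,\qquad h-d-r\equiv\theta-r=\theta\eps^{-n}.\]
This proves (a).

On either hub, $\theta\eps^{-n}$ is smaller than the radius of the port $0$. So $(Z^\eta,\mp\theta\eps^{-n})$ moves to $(R^\eta,\pm\delta\eps^{n+\eta})$, which gives (c). By (\ref{eqn:lucas}), this position equals $(R^\eta,\pm\delta\eps^{-n-\eta})$. In (b) we have $n+\eta\ge2$, so $\delta\eps^{-n-\eta}<\delta/4<1/10$. The next move therefore goes back through the same joint, to the point
\[-\frac{\theta\delta\eps^{\eta}}{\pm\delta\eps^{-n-\eta}}=\mp\theta\eps^{n+2\eta}\]
of $Z^\eta$.
\end{proof}

\section{Undecidability of the cusp problem}\label{s:main}

\subsection{The main theorem}
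Recall the non-recursive set $\E$ of section \ref{s:networks}.

\begin{thm}\label{thm:main}
Let $K$ be a real quadratic field. There are a surface $S$ and an algorithm which, given $e\ge0$, produces finite generating sets of Fuchsian groups $\Gamma_e,\Gamma_e',H_e<\PSL(2,K)$ with the following properties.
\begin{itemize}
\item[(i)] The groups $\Gamma_e$ and $\Gamma'_e$ are torsion-free non-uniform lattices with invariant trace field $K$, and both quotient surfaces are homeomorphic to $S$.
\item[(ii)] If $e\in\E$, then $\infty$ is a cusp of $\Gamma_e$ and a hyperbolic fixed point of $\Gamma'_e$, and it is not a limit point of $H_e$.
\item[(iii)] If $e\notin\E$, then $\infty$ has trivial stabilizer in $\Gamma_e$ and in $\Gamma'_e$, and it is a limit point of $H_e$.
\end{itemize}
\end{thm}

\begin{proof}
We follow the trajectory of $x=\theta\eps$ in the jigsaws of Definition \ref{def:J}. It starts at $(Z^+,\theta\eps)$.

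Suppose that $e\notin\E$. By Proposition \ref{prop:network}(b), no $b(n)$ is accepting. Parts (a) and (b) of Proposition \ref{prop:stage} show that the trajectory passes through one of $(Z^+,\pm\theta\eps^{-n})$ for every odd $n$. These positions are distinct, so Lemma \ref{lem:trajectory}(d) applies to all three jigsaws.

Suppose that $e\in\E$. By Lemma \ref{lem:unit} and Proposition \ref{prop:network}(c), $b(15^j)$ is accepting for large $j$. Let $n_0$ be the least odd positive integer for which $b(n_0)$ is accepting. The trajectory starts the stages $1,3,\ldots,n_0$ from $Z^+$, and at the end of stage $n_0$ it is in $Z^-$. It then performs the stages $n_0-2,\ldots,3,1$, if there are any. None of these is accepting, so each ends in $Z^-$. By Proposition \ref{prop:stage}(c), the trajectory now reaches one of $(R^-,\pm\delta)$. There are three cases.
\begin{itemize}
\item In $J_e^1$, the points $\pm\delta$ are vertices of $R^-$. By Lemma \ref{lem:trajectory}(a), $x$ is a cusp.
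\item In $J_e^2$, the point $\delta$ lies inside the interval of the port $5\delta/4$, and moves to
\[-\frac{5\delta}{4}-\frac{9\delta^2/16}{-\delta/4}=\delta.\]
By symmetry $-\delta$ also moves to itself. By Lemma \ref{lem:trajectory}(c), $x$ is a hyperbolic fixed point.
\item In $J_e^3$, the points $\pm\delta$ lie in gaps. By Lemma \ref{lem:trajectory}(b), $x$ is not a limit point of $H_{J_e^3}$.
\end{itemize}

Let $\Gamma_e$, $\Gamma_e'$ and $H_e$ be the conjugates of
\[\Gamma_{J_e^1}^{(2)},\qquad \Gamma_{J_e^2}^{(2)},\qquad H_{J_e^3}^{(2)}\]
by the element $z\mapsto-1/(z-x)$ of $\PSL(2,K)$, which takes $x$ to $\infty$. Their generators are computable by Lemmas \ref{lem:unit} and \ref{lem:lattice}. Passing to a subgroup of finite index does not change the cusps, the hyperbolic fixed points or the limit set, so (ii) and (iii) hold.

The surfaces $\HH/\Gamma_e$ and $\HH/\Gamma'_e$ are the mod $2$ homology covers of doubles which are all homeomorphic, so they have a common topological type $S$. Finally, the weight $\theta\delta\eps=\theta/(1-\eps^{-2})$ of the joint between $Z^+$ and $R^+$ is irrational, and Lemma \ref{lem:lattice}(3) completes the proof of (i).
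\end{proof}

\subsection{Decision problems}

\begin{cor}\label{cor:main}
Each of the four problems in Theorem \ref{thm:intro} is undecidable.
\end{cor}

\begin{proof}
An algorithm for cusps, hyperbolic fixed points or limit points, applied to $\Gamma_e$, $\Gamma'_e$ or $H_e$ respectively, would decide membership in $\E$. For the orbit problem, note that every cusp of $\Gamma_J$ lies over a vertex or the puncture of a tile of $D_J$. Using coset representatives for $\Gamma_J^{(2)}$, we can therefore compute a finite set of cusps of $\Gamma_e$ which meets every orbit of cusps. Testing whether $\infty$ is equivalent to one of them would again decide membership in $\E$.
\end{proof}

\noindent{\it Remark:} Suppose that ZFC is consistent. If $\infty$ is a cusp of $\Gamma_e$, this can be proved by exhibiting a word in the generators. So the set of $e$ for which ZFC proves that $\infty$ is not a cusp of $\Gamma_e$ is a recursively enumerable subset of the complement of $\E$. Since $\E$ is recursively enumerable but not recursive, this subset is proper. Hence there is a lattice in $\PSL(2,K)$, given by explicit matrices, for which ZFC neither proves nor refutes that $\infty$ is a cusp.

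\end{document}
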